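\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,enumerate}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\bP}{\mathbf P}
\newcommand{\bE}{\mathbf E}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cP}{\mathcal P}
\newcommand{\cV}{\mathcal V}
\newcommand{\en}{\mathfrak e}
\newcommand{\one}{\mathbf 1}
\newcommand{\dd}{\mathrm d}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\tr}{tr}
\allowdisplaybreaks

\title[Fourier's law for disordered crystals]{Fourier's law and hydrodynamic limit\\ for disordered harmonic crystals with velocity flips}
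\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 82C70; secondary 60K35, 60K37, 82C44.}
\keywords{Fourier's law; disordered harmonic crystal; renewal equation; random conductances; hydrodynamic limits}

\begin{document}
\maketitle

\begin{abstract}
We study harmonic crystals with random masses, springs and pinnings, perturbed by energy-conserving velocity flips. For such disordered systems, rigorous work has concentrated on equilibrium quantities. We prove two results out of equilibrium, for almost every disorder, in every dimension, with or without pinning. The first is Fourier's law: between two heat baths, the stationary current is inversely proportional to the length of the sample, and the temperature profile is linear. The second is a hydrodynamic limit: from thermal initial states, the energy follows the heat equation, with the same conductivity. Both rest on a renewal equation for second moments, which turns the crystal into a network of random conductances. As an application, we obtain Fourier's law and local equilibrium for disordered crystals with self-consistent reservoirs.
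\end{abstract}

\section{Introduction}
A \emph{harmonic crystal with velocity flips} is a lattice of oscillators driven by two mechanisms:
\begin{enumerate}[(i)]
\item positions and momenta follow Newton's equations for a quadratic energy;
\item when the Poisson clock of a site rings, the velocity at that site changes sign.
\end{enumerate}
Both conserve energy. The second one imitates the scattering caused by anharmonic forces, and is expected to make energy diffuse.

Deriving Fourier's law from microscopic dynamics is a classical problem \cite{BLR}. It fails for mechanism (i) alone. The current through an ordered chain does not vanish as its length grows \cite{RLL}, and with random masses it decays with an anomalous exponent \cite{AH}. Bulk noise restores normal conduction in \emph{ordered} crystals. This was proved for self-consistent reservoirs in \cite{BLL} and for a conservative noise in \cite{BO}, while hydrodynamic limits for velocity flips were obtained in \cite{Sim,Luk}.

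In this article we treat noise and quenched disorder together. We define the model, recall what is known about it, and outline our results in Section \ref{sec:summary}. Precise statements are in Section \ref{sec:results}.

\subsection{Setting and model definition}
Fix $d\ge1$, $\delta\in(0,1)$ and $\gamma>0$. A \emph{disorder} $\omega$ consists of masses $m_x\in[\delta,1/\delta]$ and pinnings $\nu_x\in[0,1/\delta]$ on the sites of $\Z^d$, and spring constants $k_b\in[\delta,1/\delta]$ on its bonds. The unpinned case $\nu\equiv0$ is allowed. The law $\bP$ of $\omega$ is invariant under the isometries of $\Z^d$ and ergodic under the translations $(\sigma_x)_{x\in\Z^d}$. I.i.d.\ disorder is an example.

Let $\Lambda=\{1,\dots,N\}^d$, $N\ge3$, and $U=(0,1)^d$. The macroscopic position of $x\in\Lambda$ is $\bar x=(x-(1,\dots,1))/(N-1)\in\bar U$. With $q_x=0$ for $x\notin\Lambda$, the Hamiltonian is
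\[
\mathcal H=\sum_{x\in\Lambda}\Big(\frac{p_x^2}{2m_x}+\frac{\nu_xq_x^2}2\Big)+\sum_{b=\{x,y\}:\ b\cap\Lambda\ne\emptyset}\frac{k_b}2(q_x-q_y)^2=\sum_{x\in\Lambda}\en_x .
\]
In the local energies $\en_x$, each spring is assigned to its lexicographically first endpoint in $\Lambda$. We consider two dynamics.

In the \emph{isolated crystal}, the Hamiltonian flow is interrupted by flips $p_x\to-p_x$, at rate $\gamma/2$ at each site.

In the \emph{open crystal}, the flips on the faces $\partial^-=\{x_1=1\}$ and $\partial^+=\{x_1=N\}$ are replaced by Langevin baths at temperatures $T_-,T_+>0$:
\[
\dd p_x=-\partial_{q_x}\mathcal H\,\dd t-\gamma_xp_x\,\dd t+\sqrt{2\gamma_xm_xT_\pm}\,\dd W_x,\qquad x\in\partial^\pm .
\]
The frictions $\gamma_x\in[\delta,1/\delta]$ are arbitrary, and the $W_x$ are independent Brownian motions. We write $\partial=\partial^-\cup\partial^+$, and set $\gamma_x=\gamma$ at every site that flips. Expectations over the dynamics and over the disorder are denoted by $\E$ and $\bE$.

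\subsection{Heat conduction with noise and disorder}
The question of heat conduction in noisy disordered chains goes back to the numerical work of Rich and Visscher \cite{RV}. Bernardin \cite{Ber} proved that the Green--Kubo conductivity, an equilibrium quantity, is positive and finite. Its behavior for weak noise was analyzed in \cite{BH}. Dhar, Venkateshan and Lebowitz \cite{DVL} improved the bounds of \cite{Ber} and studied the steady state numerically. For a one-dimensional variant with a stronger noise, Erignoux and Simon \cite{ES} derived the equilibrium fluctuations of the energy, and explained why standard methods do not give the hydrodynamic limit. On the Euler scale, without noise, see \cite{BHO}.

As far as we know, Fourier's law and the diffusive hydrodynamic limit have remained open for these disordered models, even for $d=1$. Disorder destroys both tools of the ordered case: Fourier analysis, and the explicit decomposition of the current into a gradient and a fluctuation.

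\subsection{Velocity flips and the averaging process}
Our method is adapted from Sau's analysis of the averaging process \cite{Sau}. There, second moments evolve as two free walks with a defect on the diagonal. Duhamel's formula then gives a closed renewal equation for the one quantity that the defect sees. Moreover, random fluctuations are expressed as a time integral of dissipation.

An averaging update has the form $I-P$, with $P$ a rank-one orthogonal projection. A velocity flip has the form $I-2P$, so the same scheme applies. The difference is that the renewal kernel, whose mass is below one in \cite{Sau}, now has mass exactly one. It is also symmetric in space. It therefore defines a reversible random walk, which can be homogenized.

For ordered systems, this renewal equation was used by Lukkarinen \cite{Luk}, and its stationary form by Bonetto, Lebowitz and Lukkarinen \cite{BLL}. Both works solve it by Fourier analysis. Our contribution is to control its kernel for every realization of the disorder, to homogenize it, and to pass from the kernel back to the full dynamics.

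\subsection{Summary of main results}\label{sec:summary}
\subsubsection{Fourier's law}
The steady temperatures of the open crystal are exactly the voltages in a network of long-range conductances. We show that the energy of this network is comparable to the nearest-neighbor one, uniformly in the disorder, and that long bonds are negligible. This holds even without pinning, when the damped crystal has no spectral gap. Homogenization yields a conductivity $\kappa\in(0,\infty)$.

\subsubsection{Concentration and hydrodynamic limit}
In the isolated crystal, the flips cause fluctuations of the empirical energy of order at most $N^{-d/2}$, at all times. On the timescale $N^2$, the energy solves $\partial_tT=\kappa\Delta T$. The initial state need not be in local equilibrium, but it must satisfy a moment condition. Without pinning, this condition excludes a macroscopic initial strain, which would add a second slow field. We do not treat that case.

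\section{Main results}\label{sec:results}
Constants $C$ depend only on $d,\delta,\gamma$, and may change from line to line. On lattice points $|\cdot|$ is the $\ell^1$-norm, and elsewhere it is the Euclidean norm.

\subsection{Conductivity and Fourier's law}
Let $\Phi$ be the symmetric nearest-neighbor matrix on $\Z^d$ for which $\frac12\la r,\Phi r\ra$ is the potential energy of $q_x=r_x/\sqrt{m_x}$. Set $G_t(x,y)=\dot r_t(y)$, where
\[
\ddot r+\gamma\dot r+\Phi r=0,\qquad r_0=0,\qquad\dot r_0=\one_x .
\]
Define
\begin{equation}\label{eq:kappa}
\begin{gathered}
c(x,y)=2\gamma^2\int_0^\infty G_t(x,y)^2\,\dd t,\qquad \kappa=\lim_{L\to\infty}\kappa_L,\\
\kappa_L=\inf_\chi\frac12\,\bE\sum_{|y|\le L}c(0,y)\big(y_1+\chi(\sigma_y\omega)-\chi(\omega)\big)^2 .
\end{gathered}
\end{equation}
The infimum is over bounded measurable $\chi$. The sequence $\kappa_L$ is nondecreasing.

\begin{theorem}[Fourier's law]\label{th:fourier}
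We have $0<\kappa<\infty$. The open crystal has a unique invariant probability measure $\mu_N$, and it has finite second moments. Let
\[
T_x=\mu_N(p_x^2/m_x),\qquad J_N=\sum_{x\in\partial^-}\gamma_x(T_--T_x)
\]
be the steady temperatures and the energy current entering through $\partial^-$. Let $T_*(X)=T_-+(T_+-T_-)X_1$. Then, for $\bP$-a.e.\ $\omega$,
\[
\lim_{N\to\infty}N^{2-d}J_N=\kappa\,(T_--T_+),\qquad\lim_{N\to\infty}\frac1{N^d}\sum_{x\in\Lambda}\big(T_x-T_*(\bar x)\big)^2=0 .
\]
\end{theorem}

\subsection{Concentration and hydrodynamic limit}
For the isolated crystal and $f\in C(\bar U)$, let
\[
\pi_t(f)=N^{-d}\sum_{x\in\Lambda}f(\bar x)\,\en_x(t).
\]
Let $f_t=e^{t\kappa\Delta}f$, with Neumann boundary conditions. The initial state $z_0$ is independent of the clocks, and its law may depend on $\omega$. We assume that, for some $K$ independent of $N$,
\begin{equation}\label{eq:moment}
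\E\big[\ell(z_0)^4\big]\le K\,\mathrm{Var}_1(\ell)^2\qquad\text{for every linear function $\ell$ of $(q,p)$.}
\end{equation}
Here $\mathrm{Var}_1$ is the variance under the Gibbs measure at temperature one.

\begin{theorem}[Concentration and hydrodynamic limit]\label{th:hydro}
Assume \eqref{eq:moment}.
\begin{enumerate}[(a)]
\item For all $\omega$, $N$, $t\ge0$ and $f\in C(\bar U)$,
\[
\E\Big[\big(\pi_t(f)-\E[\pi_t(f)\mid z_0]\big)^2\Big]\le K\|f\|_\infty^2\,N^{-d}.
\]
\item For $\bP$-a.e.\ $\omega$, all $f\in C(\bar U)$ and all $t_0>0$,
\[
\lim_{N\to\infty}\sup_{t\le t_0}\E\big|\pi_{N^2t}(f)-\pi_0(f_t)\big|=0 .
\]
\end{enumerate}
\end{theorem}

For a positive $T\in C(\bar U)$, the \emph{local Gibbs state} $\mu^T$ has density proportional to $\exp(-\sum_x\en_x/T(\bar x))$.

\begin{corollary}[Heat equation]\label{cor:heat}
For $\bP$-a.e.\ $\omega$, if $z_0\sim\mu^T$, then for all $t\ge0$ and $f\in C(\bar U)$,
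\[
\lim_{N\to\infty}\E\Big|\pi_{N^2t}(f)-\int_Uf\,e^{t\kappa\Delta}T\Big|=0 .
\]
\end{corollary}

The constant $\kappa$ can also be read from equilibrium fluctuations. The total energy current in the first direction is $\mathsf J(t)=\frac{\dd}{\dd t}\sum_xx_1\en_x(t)$.

\begin{corollary}[Green--Kubo formula]\label{cor:GK}
Start the isolated crystal from the Gibbs measure at a constant temperature $T$. Then, for $\bP$-a.e.\ $\omega$,
\[
\kappa=\lim_{t\downarrow0}\lim_{N\to\infty}\frac{1}{2T^2N^d\cdot N^2t}\,\E\bigg[\Big(\int_0^{N^2t}\mathsf J(s)\,\dd s\Big)^2\bigg].
\]
\end{corollary}

In \cite{Ber} the volume is sent to infinity before the time. We do not discuss that order of limits.

\subsection{Structure of the paper}
Section \ref{sec:prelim} contains deterministic estimates on the damped crystal. Theorems \ref{th:fourier} and \ref{th:hydro} are proved in Sections \ref{sec:fourier} and \ref{sec:hydro}, and the corollaries in Section \ref{sec:cor}. Section \ref{sec:sc} deals with self-consistent reservoirs.

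\section{Preliminaries}\label{sec:prelim}
Unless stated otherwise, this section applies to both dynamics. All bounds are uniform in $\omega$ and $N$.

\subsection{The damped flow}
Put $r_x=\sqrt{m_x}\,q_x$ and $v_x=p_x/\sqrt{m_x}$. Let $Br$ be the vector listing the numbers $\sqrt{\nu_x}\,q_x$ and $\sqrt{k_b}\,(q_x-q_y)$ that occur in $\mathcal H$. Then $\Phi_N=B^*B$ is the restriction of $\Phi$ to $\Lambda$, and it is positive definite. The states $z=(r,v)$ form a Euclidean space $\cV$ of dimension $2N^d$, with
\[
|z|^2=|Br|^2+|v|^2=2\mathcal H .
\]
The map $\iota z=(Br,v)$ is an isometric embedding. Each coordinate $a$ of $\iota z$ contributes to the energy of a single site $x(a)$. For $f\in C(\bar U)$, let $\hat f$ multiply coordinate $a$ by $f(\bar x(a))$, and let $H_f=\iota^*\hat f\iota$. Thus
\[
\la z,H_fz\ra=2\sum_xf(\bar x)\,\en_x,\qquad (\min f)\,I\le H_f\le(\max f)\,I .
\]

Let $u_x=(0,\one_x)$ and $P_x=u_x\otimes u_x$. The Hamiltonian flow is generated by the antisymmetric operator $A(r,v)=(v,-\Phi_Nr)$, and a flip is the reflection $F_x=I-2P_x$. The \emph{damped flow} is
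\[
S_t=e^{tM},\qquad M=A-\sum_x\gamma_xP_x .
\]
It satisfies $\frac{\dd}{\dd t}|S_tz|^2=-2\sum_x\gamma_x\la u_x,S_tz\ra^2$. An eigenvector of $M$ with imaginary eigenvalue would have $v=0$, hence $\Phi_Nr=0$, so there is none. Therefore $S_t\to0$ exponentially for fixed $N$, and
\begin{equation}\label{eq:unity}
2\int_t^\infty\sum_x\gamma_x\,S_s^*P_xS_s\,\dd s=S_t^*S_t,\qquad t\ge0 .
\end{equation}
With $\Theta(r,v)=(-r,v)$ we have $S_t^*=\Theta S_t\Theta$. Hence $G^N_t(x,y)=\la u_x,S_tu_y\ra$ is symmetric, and the coordinates of $\iota S_t^*u_x$ and $\iota S_tu_x$ agree up to signs.

For $\lambda\ge0$, define
\[
c^N_\lambda(x,y)=2\gamma_x\gamma_y\int_0^\infty e^{-\lambda t}G_t^N(x,y)^2\,\dd t,\qquad\tau_\lambda(x)=\int_0^\infty e^{-\lambda t}|S_tu_x|^2\,\dd t .
\]
An integration by parts gives
\begin{equation}\label{eq:mass}
\sum_yc^N_\lambda(x,y)=\gamma_x\big(1-\lambda\tau_\lambda(x)\big).
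\end{equation}

Let $\Gamma=\mathrm{diag}(\gamma_x)$. If $(r_t,v_t)=S_tu_x$, then for $\mathrm{Re}\,\zeta\ge0$ the Laplace transforms of $r$ and $v$ are $R(\zeta)\one_x$ and $\zeta R(\zeta)\one_x$. Here
\[
R(\zeta)=(\zeta^2+\zeta\Gamma+\Phi_N)^{-1}
\]
is a complex symmetric matrix. The next bound is of Combes--Thomas type \cite{CT}.

\begin{lemma}\label{lem:res}
There is $\eps_0=\eps_0(d,\delta,\gamma)>0$ such that, for $\mathrm{Re}\,\zeta\ge0$, $\zeta\ne0$ and $\alpha=\eps_0(|\zeta|\wedge1)^{1/2}$,
\[
\sum_ye^{2\alpha|x-y|}\,|R(\zeta)(y,x)|^2\le C\big(|\zeta|^{-3/2}\wedge|\zeta|^{-4}\big).
\]
If $|\zeta|\le1$, then also $\|BR(\zeta)\|^2_{\rm op}\le C/|\zeta|$.
\end{lemma}

\begin{proof}
Let $\varrho$ be multiplication by $e^{\alpha|\cdot-x|}$, with $\alpha\le1$. The vector $s=\varrho R(\zeta)\one_x$ solves
\[
(\zeta^2+\zeta\Gamma+\varrho\Phi_N\varrho^{-1})s=\one_x .
\]
Choose $\zeta_0\ge1$ such that $\|\zeta\Gamma+\varrho\Phi_N\varrho^{-1}\|_{\rm op}\le|\zeta|^2/2$ for $|\zeta|\ge\zeta_0$. In that range $|s|\le2|\zeta|^{-2}$.

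Now let $|\zeta|\le\zeta_0$. On a spring $b=\{y,y'\}$ with $y\in\Lambda$,
\[
(B\varrho^{\pm1}s)(b)=\varrho(y)^{\pm1}\big((Bs)(b)+O(\alpha|s(y')|)\big).
\]
Pairing the equation with $s$ therefore gives
\[
\big|\,\zeta^2|s|^2+\zeta\la s,\Gamma s\ra+|Bs|^2\,\big|\le\eta:=|s(x)|+C\alpha|s||Bs|+C\alpha^2|s|^2 .
\]
Multiply the expression inside the modulus by $\bar\zeta/|\zeta|$. All three terms then have nonnegative real part, so $|\zeta||s|^2\le C\eta$. It follows that $Q:=|Bs|^2+|\zeta||s|^2\le C\eta$. Since $\eta\le|s(x)|+C\eps_0Q$, a small $\eps_0$ gives $Q\le C|s(x)|$.

The function $s/\sqrt m$ vanishes outside $\Lambda$. Telescoping its squared modulus along a ray from $x$ yields
\[
|s(x)|^2\le C|s||Bs|\le C|\zeta|^{-1/2}Q .
\]
Hence $Q\le C|\zeta|^{-1/2}$, and $|s|^2\le C|\zeta|^{-3/2}$.

For $s=R(\zeta)g$ and $\alpha=0$, the same argument gives $Q\le C|g||s|\le C|g|(Q/|\zeta|)^{1/2}$. This proves the last claim.
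\end{proof}

\begin{lemma}\label{lem:damped}
\begin{enumerate}[(a)]
\item For all $t\ge0$, $\int_t^\infty|S_su_x|^2\,\dd s\le C(1+t)^{-1/2}$. For the isolated crystal, $\tau_0(x)=1/\gamma$.
\item If $\lambda_N\downarrow0$ or $\lambda_N\equiv0$, and $f\in C(\bar U)$, then
\[
\lim_{N\to\infty}\sup_x\int_0^\infty\sum_a\Big(1-e^{-\lambda_Nt}+|f(\bar x)-f(\bar x(a))|\Big)(\iota S_tu_x)(a)^2\,\dd t=0 .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let $(r,v)=S_tu_x$, $E=|S_tu_x|^2$ and $W=\la r,v\ra+\frac12\la r,\Gamma r\ra$. Then $W'=|v|^2-|Br|^2$. With $\gamma_*=\min(\gamma,\delta)$, the function $V=E+\gamma_*W$ satisfies
\[
0\le V\le C(E+|r|^2),\qquad V(0)=1,\qquad V'\le-\gamma_*E .
\]
Thus $\int_t^\infty E\le V(t)/\gamma_*$. For $t\ge1$, Plancherel's identity on the line $\mathrm{Re}\,\zeta=1/t$ and Lemma \ref{lem:res} give $\int_0^t|r|^2\le C\sqrt t$. Hence $tV(t)\le\int_0^tV\le C\sqrt t$, which proves the bound.

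Since $W$ vanishes at $0$ and at $\infty$, we have $\int_0^\infty E=2\int_0^\infty|v|^2$. When $\Gamma=\gamma I$, this equals $1/\gamma$.

(b) In the standard $\ell^2$-norm of $(r,v)$, the matrix $M$ has norm at most $C$. Also, $M^nu_x$ is supported within distance $n$ of $x$. So, for $t\le t_*$, the part of $\iota S_tu_x$ with $|x(a)-x|>\ell$ has norm at most $C\sum_{n\ge\ell}(Ct_*)^n/n!$. Use (a) for $t>t_*$, and let $N$, $\ell$ and $t_*$ tend to infinity in this order.
\end{proof}

\subsection{Effective conductances}
For $\theta:\Lambda\to\R$ and $\lambda\in[0,1]$, set $|\theta|_N^2=N^{-d}\sum_x\theta_x^2$ and
\[
\cE_N(\theta)=\frac{N^{2-d}}2\sum_{x,y\in\Lambda}c_\lambda^N(x,y)(\theta_x-\theta_y)^2,\qquad\cD_N(\theta)=N^{2-d}\sum_{\text{bonds }\{x,y\}\subset\Lambda}(\theta_x-\theta_y)^2 .
\]
We split $\cE_N=\cE_N^{\le L}+\cE_N^{>L}$ according to the value of $|x-y|$. Joining $x$ to $x+h$ one coordinate at a time, we obtain
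\begin{equation}\label{eq:path}
N^{2-d}\sum_{x:\ x,x+h\in\Lambda}(\theta_x-\theta_{x+h})^2\le|h|^2\,\cD_N(\theta).
\end{equation}

\begin{lemma}\label{lem:cond}
\begin{enumerate}[(a)]
\item If $|x-y|=1$, then $c_\lambda^N(x,y)\ge1/C$. In particular, $\cD_N\le C\cE_N^{\le1}$.
\item As $\ell\to\infty$, $c^N_\lambda(x,y)-c(x,y)\to0$, uniformly over $\lambda\le1/\ell$ and over sites $x,y$ at distance at least $\ell$ from $\Lambda^c$.
\item For all $L\ge0$, $\cE_N^{>L}\le\eps(L)\,\cD_N$, where $\eps(L)\le C$ and $\eps(L)\to0$ as $L\to\infty$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) For neighbors $x,y$ and $t\le1$, we have $G_t^N(x,y)=-\frac{t^2}2\Phi(x,y)+O(t^3)$, and $|\Phi(x,y)|\ge\delta^2$.

(b) The Taylor series in $t$ of $G_t^N(x,y)$ and $G_t(x,y)$ agree up to order $\ell-2$, and their $n$-th coefficients are bounded by $C^n/n!$. So the difference tends to zero uniformly on bounded time intervals. Large times are controlled by Lemma \ref{lem:damped}(a). By Fatou's lemma, that bound also holds for $G_t(x,y)^2$.

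(c) Write $R=R(i\xi)$. By Plancherel's identity,
\[
c^N_\lambda(x,y)\le C\int_\R\xi^2\,|R(x,y)|^2\,\dd\xi .
\]
Fix $\xi_1\in(0,1]$. By Lemma \ref{lem:res}, the frequencies $|\xi|>\xi_1$ contribute at most $Ce^{-2\eps_0\sqrt{\xi_1}|x-y|}$, and we apply \eqref{eq:path} to this part.

For $|\xi|\le\xi_1$ we use a commutator. Regard $\theta$ as a diagonal matrix. It commutes with $\Gamma$, so
\[
\sum_{x,y}|R(x,y)|^2(\theta_x-\theta_y)^2=\|[\theta,R]\|_{\rm HS}^2=\|R[\theta,\Phi_N]R\|_{\rm HS}^2 .
\]
For a bond $b=\{x,y\}\subset\Lambda$, the corresponding row of $B$ is $\beta_b^{\mathsf T}$, where $\beta_b=\sqrt{k_b}\,(\one_x/\sqrt{m_x}-\one_y/\sqrt{m_y})$. Moreover,
\[
[\theta,\beta_b\beta_b^{\mathsf T}]=(\theta_x-\theta_y)\sqrt{k_b/m_x}\,\big(\one_x\beta_b^{\mathsf T}-\beta_b\one_x^{\mathsf T}\big).
\]
The other rows of $B$ contribute diagonal matrices to $\Phi_N$. Hence $[\theta,\Phi_N]=Y^{\mathsf T}B-B^{\mathsf T}Y$, where $Y$ has rows $(\theta_x-\theta_y)\sqrt{k_b/m_x}\,\one_x^{\mathsf T}$ for $b\subset\Lambda$, and zero rows otherwise. Since $R$ is symmetric, Lemma \ref{lem:res} gives
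\[
N^{2-d}\,\|R[\theta,\Phi_N]R\|_{\rm HS}^2\le4N^{2-d}\,\|BR\|_{\rm op}^2\,\|YR\|_{\rm HS}^2\le C|\xi|^{-5/2}\,\cD_N(\theta).
\]
We multiply by $\xi^2$ and integrate over $|\xi|\le\xi_1$. Altogether, we may take
\[
\eps(L)=C\inf_{0<\xi_1\le1}\Big(\sqrt{\xi_1}+\sum_{|h|>L}|h|^2e^{-2\eps_0\sqrt{\xi_1}|h|}\Big).\qedhere
\]
\end{proof}

By part (b), the infinite-volume conductances $c(x,y)$ are symmetric, satisfy the lower bound in part (a), and obey $\sum_yc(x,y)\le\gamma$. By construction, they are covariant under lattice isometries.

\section{Proof of Theorem \ref{th:fourier}}\label{sec:fourier}
We first reduce the steady state to a Dirichlet problem for $\cE_N$. We then prove matching bounds on $\cE_N$, which will also be used in Section \ref{sec:hydro}.

\subsection{The renewal equation}
Let $C_t=\E[z_t\otimes z_t]$ and $T_x(t)=\la u_x,C_tu_x\ra$. A flipping site contributes
\[
\tfrac\gamma2(F_xC_tF_x-C_t)=-\gamma(P_xC_t+C_tP_x)+2\gamma T_x(t)P_x
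\]
to $\dot C_t$. By It\^o's formula, a bath contributes the same expression with $\gamma_x$ and $T_\pm$ in place of $\gamma$ and $T_x(t)$. Set $\theta_x(t)=T_x(t)$ for $x\notin\partial$, and $\theta_x(t)=T_\pm$ for $x\in\partial^\pm$. Duhamel's formula reads
\begin{equation}\label{eq:duhamel}
C_t=S_tC_0S_t^*+2\int_0^t\sum_y\gamma_y\theta_y(s)\,S_{t-s}P_yS_{t-s}^*\,\dd s .
\end{equation}
Its diagonal entries form the closed renewal equation
\begin{equation}\label{eq:renewal}
T_x(t)=\la S_t^*u_x,C_0S_t^*u_x\ra+\int_0^t\sum_y2\gamma_y\,G^N_{t-s}(x,y)^2\,\theta_y(s)\,\dd s .
\end{equation}

\begin{lemma}\label{lem:ness}
The open crystal has a unique invariant probability measure, with finite second moments. Take $\lambda=0$. The steady profile $\theta$ is the unique minimizer of $\cE_N$ among functions equal to $T_\pm$ on $\partial^\pm$. All $\theta_x$ and $T_x$ lie between $T_-$ and $T_+$, and
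\[
\cE_N(\theta)=N^{2-d}(T_--T_+)J_N .
\]
\end{lemma}

\begin{proof}
Let $O_{s,t}$ be the random linear propagator of the dynamics with $T_\pm=0$. It is a contraction. For that dynamics, $\frac{\dd}{\dd t}\tr C_t=-2\sum_{x\in\partial}\gamma_xT_x(t)$. Thus $I_x=\int_0^\infty T_x(t)\,\dd t$ is finite for $x\in\partial$.

Integrating \eqref{eq:renewal} gives $\gamma_xI_x\ge c_0^N(x,y)I_y$ for $y\notin\partial$. By Lemma \ref{lem:cond}(a) and induction on the distance to $\partial$, all $I_y$ are finite. Then \eqref{eq:duhamel} shows that $\int_0^\infty\E\|O_{0,t}\|^2\,\dd t<\infty$. Consequently,
\[
\sum_\pm\sum_{x\in\partial^\pm}\sqrt{2\gamma_xT_\pm}\int_{-\infty}^0O_{s,0}u_x\,\dd W_x(s)
\]
converges in $L^2$, and its law is invariant. Two solutions driven by the same noise differ by $O_{0,t}(z_0-z_0')$, which tends to zero. This gives uniqueness.

In the steady state, letting $t\to\infty$ in \eqref{eq:renewal} gives $\gamma_xT_x=\sum_yc_0^N(x,y)\theta_y$. By \eqref{eq:mass},
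\begin{equation}\label{eq:kirchhoff}
\gamma_x(\theta_x-T_x)=\sum_yc_0^N(x,y)(\theta_x-\theta_y).
\end{equation}
The left-hand side vanishes off $\partial$. So $\theta$ is harmonic for a connected network, and is the stated minimizer. The bounds on $\theta$ follow from the maximum principle, and each $T_x$ is an average of $\theta$.

By symmetry of $c_0^N$, the quantities in \eqref{eq:kirchhoff} sum to zero. Multiplying them by $\theta_x-T_+$ and summing gives the last claim.
\end{proof}

\subsection{Lower bound on the energy}
From now on, $\cE_N$ is defined with either $\lambda=0$ or $\lambda=N^{-2}$, for either dynamics. The next two lemmas follow the classical corrector method \cite{Kun,Bis}. We include proofs because $c_\lambda^N$ is not stationary.

We write $\theta^N\to f$ if the step function equal to $\theta^N_x$ on the cube $(x-[0,1)^d)/N$ converges to $f$ in $L^2(U)$. We use the ergodic theorem in this form: for $g\in L^1(\bP)$, almost surely,
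\begin{equation}\label{eq:ergodic}
N^{-d}\sum_{x\in\Lambda}\varphi(\bar x)\,g(\sigma_x\omega)\longrightarrow\bE[g]\int_U\varphi\qquad\text{for all }\varphi\in C(\bar U).
\end{equation}
It will be applied to countably many functions $g$ only.

Fix $L\ge1$. Consider the Hilbert space of functions $\Psi(\omega,h)$, $|h|\le L$, with
\[
\|\Psi\|^2=\frac12\,\bE\sum_{|h|\le L}c(0,h)\Psi(\omega,h)^2 .
\]
For bounded $\chi$, let $D\chi(\omega,h)=\chi(\sigma_h\omega)-\chi(\omega)$. Let $\Psi_i$ be the projection of the coordinate function $h_i$ onto the orthogonal complement of all the $D\chi$. Invariance under lattice isometries gives
\[
\la\Psi_i,h_k\ra=\la\Psi_i,\Psi_k\ra=\kappa_L\one_{i=k} .
\]

The isometry $\Psi(\omega,h)\mapsto\Psi(\sigma_h\omega,-h)$ changes the sign of $h_i$ and of each $D\chi$, hence that of $\Psi_i$. So the flux
\[
j_i(x,y)=c(x,y)\,\Psi_i(\sigma_x\omega,y-x)\,\one_{|x-y|\le L}
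\]
is antisymmetric. Since $0=\la\Psi_i,D\chi\ra=-\bE[\chi\sum_yj_i(0,y)]$ for all $\chi$, we also have $\sum_yj_i(x,y)=0$ almost surely.

\begin{lemma}\label{lem:liminf}
We have $0<\kappa<\infty$, and the following holds for $\bP$-a.e.\ $\omega$. Along any sequence on which $|\theta^N|_N+\cE_N(\theta^N)$ is bounded, a subsequence of $\theta^N$ converges to some $f\in H^1(U)$. Along that subsequence,
\[
\liminf\cE_N(\theta^N)\ge\kappa\int_U|\nabla f|^2 .
\]
If $\theta^N=T_\pm$ on $\partial^\pm$, then $f$ has traces $T_\pm$ on the corresponding faces.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:cond}(a), the multilinear interpolations of $\theta=\theta^N$ on the grid $\{\bar x\}$ are bounded in $H^1(U)$. They differ from the step functions by $O(1/N)$ in $L^2(U)$. This gives the compactness and the statement on traces.

Fix $L$ and $\varphi\in C_c^\infty(U;\R^d)$. In $\cE_N$, keep only the pairs with $\bar x\in\operatorname{supp}\varphi$ and $|x-y|\le L$. For these pairs, replacing $c_\lambda^N$ by $c$ costs $o(1)$, by Lemma \ref{lem:cond}(b) and \eqref{eq:path}. Now use $s^2\ge2as-a^2$, with
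\[
s=N(\theta_y-\theta_x),\qquad a=\sum_i\varphi_i(\bar x)\,\Psi_i(\sigma_x\omega,y-x).
\]
Applying \eqref{eq:ergodic} to the terms $a^2$, we get
\[
\cE_N(\theta)\ge N^{1-d}\sum_i\sum_{x,y}\varphi_i(\bar x)\,j_i(x,y)(\theta_y-\theta_x)-\kappa_L\int_U|\varphi|^2-o(1).
\]
The flux is antisymmetric and divergence-free, so the first term equals
\[
-N^{1-d}\sum_{i,y}\theta_y\sum_xj_i(y,x)\big(\varphi_i(\bar x)-\varphi_i(\bar y)\big)=-N^{-d}\sum_{i,y}\theta_y\,\nabla\varphi_i(\bar y)\cdot g_i(\sigma_y\omega)+o(1).
\]
Here $g_i=\sum_hj_i(0,h)\,h$ belongs to $L^2(\bP)$, and its mean is $2\kappa_L$ times the $i$-th basis vector. The error is $o(1)$ by Taylor's formula, the Cauchy--Schwarz inequality, and \eqref{eq:ergodic} for $(\sum_h|j_i(0,h)|)^2$.

By \eqref{eq:ergodic} for $g_i$ and $|g_i|^2$, the step functions built from $g_i(\sigma_y\omega)$ converge weakly in $L^2(U)$ to this mean. Since $\theta^N\to f$ strongly,
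\[
\liminf\cE_N(\theta^N)\ge\kappa_L\int_U\big(2\nabla f\cdot\varphi-|\varphi|^2\big).
\]
Optimize over $\varphi$, and let $L\to\infty$.

Taking $\theta_x=\bar x_1$ and using $\cE_N\le C\cD_N$, we find $\kappa\le C$. Finally, each $D\chi(\cdot,h)$ has mean zero. So Jensen's inequality and the lower bound on nearest-neighbor conductances give $\kappa\ge\kappa_1\ge1/C$.
\end{proof}

\subsection{Upper bound on the energy}
\begin{lemma}\label{lem:limsup}
For $\bP$-a.e.\ $\omega$, all $f\in C^\infty(\bar U)$ and all $\eps>0$, there is a sequence $\theta^N\to f$ with $\theta^N_x=f(\bar x)$ on $\partial$ and
\[
\limsup\cE_N(\theta^N)\le\kappa\int_U|\nabla f|^2+\eps .
\]
\end{lemma}

\begin{proof}
Fix $L$. Take $\varphi\in C_c^\infty(U;\R^d)$, and take $\chi_i$ from a fixed sequence of bounded functions along which $h_i+D\chi_i\to\Psi_i$. Set
\[
\theta_x^N=f(\bar x)+\frac1N\sum_i\varphi_i(\bar x)\,\chi_i(\sigma_x\omega).
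\]
Uniformly in $x$ and $|h|\le L$,
\[
N(\theta^N_{x+h}-\theta^N_x)=\nabla f(\bar x)\cdot h+\sum_i\varphi_i(\bar x)\,D\chi_i(\sigma_x\omega,h)+O(1/N).
\]
These increments and the conductances are bounded, so a boundary layer of width $o(N)$ is negligible. By Lemma \ref{lem:cond}(b) and \eqref{eq:ergodic},
\[
\cE_N^{\le L}(\theta^N)\longrightarrow\int_U\Big\|\nabla f(X)\cdot h+\sum_i\varphi_i(X)\,D\chi_i\Big\|^2\,\dd X .
\]
As $\varphi\to\nabla f$ in $L^2(U)$ and $h_i+D\chi_i\to\Psi_i$, the right-hand side tends to $\kappa_L\int_U|\nabla f|^2$, which is at most $\kappa\int_U|\nabla f|^2$. By Lemma \ref{lem:cond}(a) and (c), we have $\cE_N\le(1+C\eps(L))\,\cE_N^{\le L}$. It remains to choose $L$ large at the outset.
\end{proof}

\subsection{Conclusion of the proof of Theorem \ref{th:fourier}}
Let $\theta^N$ be the minimizer of Lemma \ref{lem:ness}. Lemma \ref{lem:limsup} with $f=T_*$ gives
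\[
\limsup\cE_N(\theta^N)\le\kappa\,(T_+-T_-)^2 .
\]
By Lemma \ref{lem:liminf}, every subsequential limit $f$ has traces $T_\pm$. Integrating along the first coordinate, such an $f$ satisfies $\int_U|\nabla f|^2\ge(T_+-T_-)^2$, with equality only if $f=T_*$. Hence
\[
\theta^N\to T_*,\qquad\cE_N(\theta^N)\to\kappa\,(T_+-T_-)^2 .
\]
Lemma \ref{lem:ness} now gives the limit of $J_N$; when $T_-=T_+$, it gives $J_N=0$. The profiles $T$ and $\theta^N$ are bounded and agree off $\partial$, so the temperatures converge as well.\qed

\section{Proof of Theorem \ref{th:hydro}}\label{sec:hydro}
We follow quadratic observables in the norm $\|H\|_N^2=N^{-d}\tr H^*H$. Note that $\|H_f\|_N\le\sqrt2\,\|f\|_\infty$. The first step reconstructs an observable from a temperature profile. For $\theta:\Lambda\to\R$, let
\[
\cJ_\lambda\theta=2\int_0^\infty e^{-\lambda t}\sum_x\gamma_x\theta_x\,S_t^*P_xS_t\,\dd t .
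\]

\begin{lemma}\label{lem:lift}
Let $f,g\in C(\bar U)$, let $\theta^N\to f$, and let $\lambda=0$ or $\lambda=N^{-2}$. For either dynamics and every $\omega$,
\[
\|\cJ_\lambda\theta^N-H_f\|_N\to0,\qquad\|H_gH_f-H_{gf}\|_N\to0,\qquad N^{-d}\tr H_f\to2\int_Uf .
\]
\end{lemma}

\begin{proof}
By \eqref{eq:unity} at $t=0$,
\[
\iota\cJ_\lambda\theta^N-\hat f\iota=\int_0^\infty\sum_x2\gamma_x\,\big[(e^{-\lambda t}\theta^N_x-\hat f)\,\iota S_t^*u_x\big]\otimes S_t^*u_x\,\dd t .
\]
The same identity says that $z\mapsto(\la S_t^*u_x,z\ra)_{x,t}$ is an isometry into $L^2$ of the measure $2\gamma_x\,\dd t$. Composing with an isometry does not increase Hilbert--Schmidt norms, so
\[
\|\iota\cJ_\lambda\theta^N-\hat f\iota\|_N^2\le N^{-d}\sum_x2\gamma_x\int_0^\infty\big|(e^{-\lambda t}\theta^N_x-\hat f)\,\iota S_t^*u_x\big|^2\,\dd t .
\]
By Lemma \ref{lem:damped}, this is at most $CN^{-d}\sum_x(\theta^N_x-f(\bar x))^2+o(1)$, which tends to zero.

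Applying $\iota^*$ gives the first claim. It follows that $\|\iota H_f-\hat f\iota\|_N\to0$, and applying $\iota^*\hat g$ gives the second claim.

The third claim does not involve the dynamics, so we may use the isolated crystal. There $\tr\cJ_0\theta=2\sum_x\theta_x$, because $\gamma\tau_0=1$. We conclude with the bound $N^{-d}|\tr H|\le\sqrt2\,\|H\|_N$.
\end{proof}

In the rest of this section the crystal is isolated. Then $z_t=O_tz_0$, where $O_t$ is orthogonal and independent of $z_0$. For symmetric $H$, let $\cP_tH=\E[O_t^*HO_t]$. This is a contraction semigroup for $\|\cdot\|_N$, with generator
\begin{equation}\label{eq:gen}
\begin{aligned}
\cG H&=HA-AH+\frac\gamma2\sum_x(F_xHF_x-H)\\
&=M^*H+HM+2\gamma\sum_x\la u_x,Hu_x\ra P_x .
\end{aligned}
\end{equation}

\begin{proposition}\label{pr:semigroup}
For $\bP$-a.e.\ $\omega$, all $f\in C(\bar U)$ and all $t_0>0$,
\[
\lim_{N\to\infty}\sup_{t\le t_0}\|\cP_{N^2t}H_f-H_{f_t}\|_N=0 .
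\]
\end{proposition}

\begin{proof}
Cosine polynomials are dense in $C(\bar U)$. So we may assume that $f$ is a product of cosines, with Neumann boundary conditions and $\kappa\Delta f=-\mu f$. Put
\[
g=(1+\mu)f,\qquad\lambda=N^{-2},\qquad H=\lambda(\lambda-\cG)^{-1}H_g .
\]
We claim that $\|H-H_f\|_N\to0$.

Let $\theta_x=\la u_x,Hu_x\ra$. The second form of $\cG$ in \eqref{eq:gen} gives
\begin{equation}\label{eq:resolvent}
H=\lambda\int_0^\infty e^{-\lambda t}S_t^*H_gS_t\,\dd t+\cJ_\lambda\theta .
\end{equation}
Taking diagonal entries and using \eqref{eq:mass}, we obtain the Laplace transform of the renewal equation:
\[
\gamma\tau_\lambda(x)\,\theta_x+N^2\sum_yc_\lambda^N(x,y)(\theta_x-\theta_y)=b_x,
\]
where $b_x=\gamma\int_0^\infty e^{-\lambda t}\la S_tu_x,H_gS_tu_x\ra\,\dd t$. Hence $\theta$ minimizes
\[
N^{-d}\sum_x\big(\gamma\tau_\lambda(x)\,\theta_x^2-2b_x\theta_x\big)+\cE_N(\theta).
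\]
By Lemma \ref{lem:damped}, $\gamma\tau_\lambda(x)\to1$ and $b_x-g(\bar x)\to0$, uniformly in $x$. Comparison with the zero function shows that $|\theta|_N+\cE_N(\theta)$ is bounded.

By Lemmas \ref{lem:liminf} and \ref{lem:limsup}, the functional
\[
\phi\longmapsto\int_U\big(\phi^2-2g\phi+\kappa|\nabla\phi|^2\big),\qquad\phi\in H^1(U),
\]
is no larger at any subsequential limit of $\theta$ than at $f$. Its unique minimizer is $f$. Thus $\theta\to f$, and $\|\cJ_\lambda\theta-H_f\|_N\to0$ by Lemma \ref{lem:lift}.

Taking traces in \eqref{eq:unity} and using Lemma \ref{lem:damped}(a), we get $\|S_t\|_N^2\le C(1+t)^{-1/2}$. So the first term in \eqref{eq:resolvent} tends to zero, and the claim is proved.

Since $N^2\cG H=H-H_g$, the claim gives $\|N^2\cG H+\mu H\|_N\to0$. Differentiating $s\mapsto e^{-\mu s}\cP_{N^2(t-s)}H$, we conclude that
\[
\|\cP_{N^2t}H-e^{-\mu t}H\|_N\le t\,\|N^2\cG H+\mu H\|_N\longrightarrow0 .\qedhere
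\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:hydro}]
At temperature one, $z$ is a standard Gaussian vector in $\cV$. So \eqref{eq:moment} says that $\E\la a,z_0\ra^4\le K|a|^4$ for all $a\in\cV$. Since $O_s$ is orthogonal and independent of $z_0$, every $z_s$ satisfies the same bound. A related observation for Gaussian mixtures is used in \cite{Sim}.

(a) As in \cite[Section 5]{Sau}, we bound the fluctuations by the integrated dissipation. Let $H_s=\cP_{t-s}H_f$. The process $\la z_s,H_sz_s\ra$, $s\le t$, is a martingale. Its total increment $Y$ satisfies
\[
\E Y^2=\frac\gamma2\int_0^t\sum_x\E\big\la z_s,(F_xH_sF_x-H_s)z_s\big\ra^2\,\dd s .
\]
Let $h=H_su_x-\la u_x,H_su_x\ra u_x$. Then
\[
F_xH_sF_x-H_s=-2(u_x\otimes h+h\otimes u_x),
\]
and the squared Hilbert--Schmidt norm of this operator is $8|h|^2$. By the Cauchy--Schwarz inequality, the expectation in the integrand is at most $16K|h|^2$. On the other hand, the first form of $\cG$ in \eqref{eq:gen} gives
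\[
\frac{\dd}{\dd s}\|H_s\|_{\rm HS}^2=\frac\gamma2\sum_x\|F_xH_sF_x-H_s\|_{\rm HS}^2 .
\]
Therefore $\E Y^2\le2K\|H_f\|_{\rm HS}^2\le4KN^d\|f\|_\infty^2$. Since $\pi_t(f)-\E[\pi_t(f)\mid z_0]=Y/(2N^d)$, this proves (a).

(b) Let $Z=\cP_{N^2t}H_f-H_{f_t}$. We have
\[
\E[\pi_{N^2t}(f)\mid z_0]-\pi_0(f_t)=\frac{\la z_0,Zz_0\ra}{2N^d}.
\]
Diagonalizing $Z$ gives $\E|\la z_0,Zz_0\ra|\le\sqrt K\,\tr|Z|\le\sqrt{2K}\,N^d\,\|Z\|_N$. Now apply Proposition \ref{pr:semigroup} and part (a).
\end{proof}

\section{Proofs of Corollaries \ref{cor:heat} and \ref{cor:GK}}\label{sec:cor}
\begin{proof}[Proof of Corollary \ref{cor:heat}]
The state $\mu^T$ is a centered Gaussian with covariance $H_{1/T}^{-1}\le\|T\|_\infty I$. So \eqref{eq:moment} holds, and $\pi_0(f_t)$ has variance $O(N^{-d})$. By Lemma \ref{lem:lift},
\begin{equation}\label{eq:inverse}
\|H_{1/T}^{-1}-H_T\|_N\le\|T\|_\infty\,\|I-H_{1/T}H_T\|_N\longrightarrow0 .
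\end{equation}
Using that lemma again,
\[
\E\,\pi_0(f_t)=\frac{\tr(H_{f_t}H_{1/T}^{-1})}{2N^d}\longrightarrow\int_Uf_t\,T=\int_Uf\,e^{t\kappa\Delta}T .
\]
Theorem \ref{th:hydro}(b) concludes the proof.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:GK}]
Let $f(X)=X_1$. By conservation of energy, the integrated current is the increment of $\frac{N-1}2\la z_s,H_fz_s\ra$. By stationarity and Wick's formula, its second moment is
\[
(N-1)^2\,T^2\tr\big(H_f(H_f-\cP_{N^2t}H_f)\big).
\]
By Proposition \ref{pr:semigroup} and Lemma \ref{lem:lift}, this equals $2T^2N^{d+2}\big(\int_Uf(f-f_t)+o(1)\big)$. Finally, $t^{-1}\int_Uf(f-f_t)\to\kappa\int_U|\nabla f|^2=\kappa$ as $t\downarrow0$, by the spectral theorem.
\end{proof}

\section{An application to self-consistent reservoirs}\label{sec:sc}
In the model of \cite{BRV,RV} there are no flips. Instead, every site $x$ is coupled to a Langevin bath with friction $\gamma_x$ and temperature $\theta_x$. One sets $\theta=T_\pm$ on $\partial^\pm$. The other temperatures are \emph{self-consistent} if, in the steady state, no inner bath exchanges energy with the crystal on average.

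This model has the same second moments as the flip model, as observed in \cite{DVL}. We use this to extend the Fourier law of \cite{BLL} to disordered crystals. We also obtain local equilibrium in the sense of relative entropy.

\begin{proposition}[Self-consistent reservoirs]
There is a unique self-consistent profile. Its steady state $\mu^{\rm sc}_N$ satisfies both limits in Theorem \ref{th:fourier}, with the same $\kappa$. Moreover, for $\bP$-a.e.\ $\omega$,
\[
\lim_{N\to\infty}N^{-d}\,\mathrm{Ent}\big(\mu_N^{\rm sc}\,\big|\,\mu^{T_*}\big)=0 .
\]
\end{proposition}

\begin{proof}
For given bath temperatures $\theta$, the steady state is a centered Gaussian with covariance
\[
\Sigma=2\int_0^\infty\sum_y\gamma_y\theta_y\,S_tP_yS_t^*\,\dd t=\Theta(\cJ_0\theta)\Theta .
\]
Thus \eqref{eq:kirchhoff} holds, and its left-hand side is the mean power supplied by the bath at $x$. Self-consistency therefore means that $\theta$ is the minimizer of Lemma \ref{lem:ness}. This proves the first two claims.

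We know that $\theta\to T_*$, and $\Theta$ commutes with $H_{T_*}$. With $\Sigma'=H_{1/T_*}^{-1}$, Lemma \ref{lem:lift} and \eqref{eq:inverse} give $\|\Sigma-\Sigma'\|_N\to0$. By \eqref{eq:unity}, the spectrum of $\Sigma$ lies between $T_-$ and $T_+$, as does that of $\Sigma'$. So the eigenvalues $s_i$ of $\Sigma'^{-1/2}\Sigma\,\Sigma'^{-1/2}$ stay in a fixed compact subset of $(0,\infty)$. Hence, for some $C'=C'(T_-,T_+)$,
\[
\mathrm{Ent}\big(\mu_N^{\rm sc}\,\big|\,\mu^{T_*}\big)=\frac12\sum_i(s_i-1-\log s_i)\le C'\,\|\Sigma-\Sigma'\|_{\rm HS}^2=o(N^d).\qedhere
\]
\end{proof}

\end{document}
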